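# The number of favorite sites of an arbitrary random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irreducible random walk on $\mathbb Z^d$ we determine, up to constants, the probability that $k+1$ sites share the maximal local time while that maximum equals $m$. It is $p_m^k$, with $p_m$ explicit in terms of the truncated Green function. Almost surely, there are infinitely often more than $k$ favorite sites if and only if $\sum_m p_m^k=\infty$. The upper limit of the number of favorite sites is $3$ for all centered walks with finite variance in dimensions one and two, and on periodic planar lattices without leaves. Every larger integer is attained by some recurrent planar walk. For transient walks we find the growth rate and, for $d\ge3$, an integral test.

## 1 Introduction

Let $(S_n)_{n\ge0}$ be a random walk on $\mathbb Z^d$, $d\ge1$, with i.i.d. steps and $S_0=0$. We assume only that it is irreducible. Write
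$$\xi(x,n)=\#\{0\le j\le n:S_j=x\},\qquad \xi^*(n)=\max_x\xi(x,n),$$
and let $\mathcal K(n)=\{x:\xi(x,n)=\xi^*(n)\}$ be the set of favorite sites. For simple random walk, the growth of $\xi^*$ was found by Erdős and Taylor [6] when $d\ge3$, and by Dembo, Peres, Rosen and Zeitouni [2] when $d=2$.

Erdős and Révész [4] asked the following about simple random walk:
$$\text{for which } r \text{ does } \#\mathcal K(n)=r \text{ hold infinitely often?}\tag{1.1}$$
They proved that every $r$ occurs if $d\ge3$ [5]. For $d=1$, Tóth [11], building on [12], excluded $r\ge4$, and Ding and Shen [3] showed that $r=3$ occurs. Hao, Li, Okada and Zheng [7] proved that $\limsup\#\mathcal K(n)=3$ also for $d=2$. For $d\ge3$ they identified $\limsup\#\mathcal K(n)/\log\log n$, a result carried over to the biased nearest-neighbor walk on $\mathbb Z$ by Zhou, Hu and Song [14].

The recurrent results depend on special features of simple random walk, namely the Ray–Knight theorems on $\mathbb Z$ and domino tilings of $\mathbb Z^2$. The authors of [7] ask for an argument that covers other lattices and other walks. They also note a gap in their estimates. At maximal local time $m$, they bound the cost of each extra favorite site from below by $m^{-1/2}$, and from above only by $m^{-\kappa}$ with $\kappa$ slightly larger than $1/3$.

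### 1.1 Main results

We answer (1.1) for all irreducible walks and close this gap. Put
$$\mathcal N_m=\max\{\#\mathcal K(n):\xi^*(n)=m\},\qquad g(n)=\sum_{j=0}^n\mathbb P(S_j=0),$$
$$p_m=\sup_{n\ge2}\ \min\left\{\frac1{g(n)},\ \sqrt{\frac{\log n}{m\,g(n)}}\right\}.\tag{1.2}$$

**Theorem 1.1.** *For every irreducible random walk on $\mathbb Z^d$ and every $k\ge1$,*
$$\mathbb P(\mathcal N_m>k)\asymp p_m^k\qquad\text{as }m\to\infty.$$
*Moreover, almost surely,*
$$\limsup_{n\to\infty}\#\mathcal K(n)=\sup\Big\{k+1:\ \sum_mp_m^k=\infty\Big\}.$$

Since $p_m\gtrsim m^{-1/2}$, the upper limit is never smaller than $3$. Two cases are worth singling out.

* If $g(n)\gtrsim\log n$, then $\mathbb P(\mathcal N_m>k)\asymp m^{-k/2}$ and the upper limit is $3$. This covers every centered walk with finite variance on $\mathbb Z$ or $\mathbb Z^2$, and so contains the theorems of [3, 11] and [7, Theorem 1.1].
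* If $g(n)\asymp(\log n)^a$ with $0<a<1$, then $p_m\asymp m^{-a/(1+a)}$ and the upper limit is $2+\lfloor1/a\rfloor$. An example is the walk on $\mathbb Z^2$ with $\mathbb P(S_1=x)\propto|x|^{-4}(\log(1+|x|))^{-a}$ for $x\neq0$. Its characteristic function satisfies $1-\varphi(\theta)\asymp|\theta|^2(\log\frac1{|\theta|})^{1-a}$ near $0$, and Fourier inversion gives the stated order of $g$.

The possible values of the upper limit are therefore exactly $3,4,5,\dots,\infty$. For transient walks we can say more.

**Theorem 1.2.** *Suppose the walk is transient. Let $\gamma=\mathbb P(S_n\ne0\ \forall n\ge1)$ and $\beta=-1/\log\gamma$. Then almost surely*
$$\limsup_{n\to\infty}\frac{\#\mathcal K(n)}{\log\log n}=\beta.$$
*Suppose also that $\sum_{j>n}\mathbb P(S_j=0)=o(1/\log\log n)$, as is always the case for $d\ge3$. Then for any positive integers $k_m$, the probability that $\mathcal N_m>k_m$ infinitely often is $0$ if $\sum_m\gamma^{k_m}<\infty$, and $1$ otherwise. In particular, almost surely,*
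$$\limsup_{n\to\infty}\frac{\#\mathcal K(n)-\beta\log\log n}{\log\log\log n}=\beta.$$

The method does not need translation invariance.

**Theorem 1.3.** *Consider simple random walk on an infinite connected graph in which all degrees are at least $2$ and all balls of radius $r\geq1$ have at most $Cr^2$ vertices. Then $\mathbb P(\mathcal N_m>k)\lesssim m^{-k/2}$, and $\limsup\#\mathcal K(n)\le3$ almost surely. If in addition*
$$\sup_x\sum_{j\le n}\mathbb P^x(S_j=x)\lesssim\log n,\tag{1.3}$$
*then $\mathbb P(\mathcal N_m>k)\asymp m^{-k/2}$, and $\limsup\#\mathcal K(n)=3$ almost surely.*

A bounded-degree graph roughly isometric to $\mathbb Z^2$ has quadratic growth and satisfies $\sup_x\mathbb P^x(S_n=x)\lesssim1/n$; see [13, Sections 4 and 14]. Both parts of Theorem 1.3 thus apply to every doubly periodic lattice without leaves.

### 1.2 Sketch of the proof

As in [7, 11], we measure time by the maximal local time $m$. The central estimate is Proposition 4.1: when the maximum first equals $m$, the expected number of sites with local time at least $m-r$ is at most $2e^{Crp_m}$.

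Its proof uses no asymptotics of $\xi^*$. Consider the event that some site $y$ reaches level $m$ during a given excursion from $x$. Since excursions are exchangeable, this event can be likely only if $x$ has made too few long excursions. To rule out such a shortage, we resample the excursions from $x$ that stay in a set $B\not\ni y$. This changes the rank of $y$ by at most $\#B$, and the expected number of sites of rank at most $L$ is $L$.

Proposition 4.1 shows that about $1/p_m$ short loops can be inserted at a near-favorite site at bounded cost. Inserting loops at $k+1$ tied sites gives the upper bound on $\mathbb P(\mathcal N_m>k)$. For the lower bound we show that many sites lie within $O(1/p_m)$ of the maximum, and insert loops to make $k+1$ of them tie. The upper bound is uniform in the initial local times, which gives the second moment estimate we need.

Several ideas come from earlier work. Varying the number of short loops to compare a tie with many disjoint configurations is used, for two-step loops, in [7]. Ding and Shen [3] use a related perturbation, and our second moment argument has the same form as theirs. Li and Zheng [8] insert and remove general simple loops in a different problem. In the transient case, the exclusion of close pairs and the upper bound follow the plan of [7], which relies on [1].

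**Remark 1.4.** We do not know whether $m^{k/2}\mathbb P(\mathcal N_m>k)$ converges for planar simple random walk. We also do not address the escape rate of the favorite sites.

### 1.3 Organization and conventions

Section 2 contains preliminaries. Section 3 treats transient walks, and Section 4 treats recurrent walks and graphs.

Constants $c,C$ may depend on the chain and on the fixed parameters $k,K,L$. They never depend on $m$, on the starting point, or on the quota introduced below. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

## 2 Preliminaries

Let $T_m^k$ be the first time at which $k$ sites have local time at least $m$, and let $X_m^k=S_{T_m^k}$. Then
$$\{\mathcal N_m>k\}=\{T_m^{k+1}<T_{m+1}^1\},\qquad \limsup_n\#\mathcal K(n)=\limsup_m\mathcal N_m.$$
The natural filtration is $(\mathcal F_n)$. For a finite path $\eta$, let $\mu(\eta)$ be the probability that the chain begins by following $\eta$.

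An *excursion* from $x$ is the path between two successive visits to $x$. A *loop* at $x$ is an excursion $\omega$ from $x$, of probability $q(\omega)>0$, that visits no other site twice.

### 2.1 Two properties of the chain

In the recurrent case, most of the argument uses only the following two properties.

**(A)** There are $\ell<\infty$ and $q>0$ such that each site $x$ carries two loops $\omega_x,\omega'_x$ that meet only at $x$, have at most $\ell$ vertices, and have probability at least $q$. Each site lies on at most $\ell$ of these loops. For some partial order on the sites, $x$ is the least vertex of $\omega_x$ for every $x$.

**(B)** There are sets $x\in B_1(x)\subset B_2(x)\subset\cdots$ and numbers $V_1\le V_2\le\cdots$ such that $\#B_j(x)\le V_j$, and $y\in B_j(x)$ if and only if $x\in B_j(y)$. An excursion from $x$ leaves $B_j(x)$ with probability at most $2^{-j}$. There is a sequence $p_m\in(0,1]$, decreasing to $0$, with $\sqrt m\,p_m$ non-decreasing and
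$$\min\Big\{2^{-j},\ \sqrt{2^{-j}\log V_{j+1}/m}\Big\}\le C_0\,p_m\qquad\text{for all }j,m\ge1.\tag{2.1}$$

We use repeatedly that $p_m\gtrsim m^{-1/2}$, and that $p_t\le\sqrt2\,p_u$ for $t\ge u/2$.

For a walk on $\mathbb Z^d$ and $n\ge2$, put $G_n(y)=\sum_j(1-1/n)^j\,\mathbb P(S_j=y)$. Then $\sum_yG_n(y)=n$ and $G_n(y)\le G_n(0)$. Cutting time into intervals of length $n$ shows that $G_n(0)\asymp g(n)$.

**Lemma 2.1.** *Every irreducible walk on $\mathbb Z^d$ satisfies (A). If it is recurrent, it satisfies (B) with $p_m$ as in (1.2). The walks of Theorem 1.3 are recurrent and satisfy (A) and (B) with $p_m=m^{-1/2}$.*

*Proof.* On $\mathbb Z^d$, fix a loop with at least two vertices. Let $\omega_x$ and $\omega'_x$ be its translates, re-rooted at $x$, whose lexicographically least and greatest vertices respectively are $x$. This gives (A).

For (B), let $D_n=\{y:G_n(-y)\ge G_n(0)/2\}$, so that $\#D_n\le2n/G_n(0)$. The ratio $G_n(-y)/G_n(0)$ equals $\mathbb E^y(1-1/n)^H$, where $H$ is the hitting time of $0$. Hence $D_n$ increases with $n$.

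Visits to $0$ after the exit from $D_n$ contribute at most $G_n(0)/2$ to $G_n(0)$. The expected number of visits before that exit is therefore at least $G_n(0)/2$. So an excursion leaves $D_n$ with probability at most $2/G_n(0)$.

Let $n_j$ be minimal with $G_{n_j}(0)\ge2^{j+1}$, so that $g(n_j)\asymp2^j$. Take $B_j(x)=x+(D_{n_j}\cup-D_{n_j})$ and $V_j=n_j$. Then (2.1) follows by taking $n=n_{j+1}$ in (1.2). The monotonicity properties of $p_m$ are clear from (1.2), and $p_m\to0$ because $g(n)\to\infty$.

Now consider a graph as in Theorem 1.3. Its degrees are bounded. Fix an infinite self-avoiding path. For $x$ on this path let $x^+$ be the next vertex, and otherwise let $x^+$ be a neighbor closer to the path. Take $\omega_x=(x,x^+,x)$, and let $\omega'_x$ use another neighbor. The map $x\mapsto x^+$ has no cycles, so (A) holds.

Let $E_i$ be the number of edges joining the spheres of radii $i$ and $i+1$ about $x$. By Cauchy–Schwarz and the volume bound, $\sum_{r\le i<2r}1/E_i\ge c$. The Nash-Williams inequality [9, Chapter 2] says that the resistance from $x$ to the complement of the ball of radius $r$ is at least $\sum_{i\le r}1/E_i$, which is $\gtrsim\log r$. So the walk is recurrent, and (B) holds for balls of radius $\exp(C2^j)$, with $\log V_j\lesssim2^j$. ∎

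### 2.2 Inserting loops

Let $\omega$ be a loop at $x$. For a finite path $\eta$, let $\rho_\omega(\eta)$ be the fraction of its completed excursions from $x$ that equal $\omega$, divided by $q(\omega)$.

**Lemma 2.2.** *Fix loops $\omega_1,\dots,\omega_J$ and a set $\Gamma$ of finite paths that visit all their roots. Consider all sequences $\eta_0\in\Gamma,\eta_1,\dots,\eta_J$ in which $\eta_i$ is obtained from $\eta_{i-1}$ by inserting $\omega_i$ at some visit to its root. Let $\Gamma'$ be the set of possible $\eta_J$. If $\prod_i\rho_{\omega_i}(\eta_i)\le w(\eta_J)$ for every such sequence, then*
$$\mu(\Gamma)\le\sum_{\eta\in\Gamma'}w(\eta)\mu(\eta).$$

*Proof.* Let $I$ be the Markov kernel that inserts $\omega$ at a uniformly chosen visit to its root. Let $I^*$ be the kernel that deletes a uniformly chosen copy of $\omega$.

The visits at which insertion turns $\eta$ into $\eta'$ correspond one-to-one to the copies whose deletion turns $\eta'$ into $\eta$. The number of visits to the root in $\eta$ equals the number of completed excursions in $\eta'$, and $\mu(\eta')=q(\omega)\mu(\eta)$. Therefore
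$$\mu(\eta)I(\eta,\eta')=\rho_\omega(\eta')\mu(\eta')I^*(\eta',\eta).$$
Apply this $J$ times and sum over all sequences. ∎

### 2.3 Sites that are easy to hit

For a recurrent walk on $\mathbb Z^d$, let $R(y)$ be the expected number of visits to $0$ strictly before hitting $y$. For $y\ne0$, an excursion from $0$ visits $y$ with probability $1/R(y)$.

**Lemma 2.3.** *For large $n$, at least $c\sqrt n$ sites $y\ne0$ satisfy $R(y)\le Cg(n)$.*

*Proof.* Let $\psi(\theta)=1-\mathbb Ee^{i\theta\cdot S_1}$, and let $\int$ denote the average over $[-\pi,\pi]^d$. On this cube $\operatorname{Re}\psi\ge c|\theta|^2$ [10, P7.5]. In particular $G_n(0)\lesssim\sqrt n$ by Fourier inversion.

Kill the walk with probability $1/N$ at each step. The expected number of visits to $0$ before hitting $y$ is then
$$G_N(0)-\frac{G_N(y)G_N(-y)}{G_N(0)}\le2G_N(0)-G_N(y)-G_N(-y).$$
Letting $N\to\infty$, Fourier inversion and dominated convergence give
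$$R(y)\le2\int(1-\cos\theta\cdot y)\operatorname{Re}\frac1\psi.$$

Let $\zeta$ have law $G_n(\cdot)/n$. Its characteristic function is $\kappa/(\kappa+\psi)$, where $\kappa=1/(n-1)$. Writing $a=\operatorname{Re}\psi$, we have
$$\operatorname{Re}\frac{\psi}{\kappa+\psi}\cdot\operatorname{Re}\frac1\psi=\frac{\kappa a^2/|\psi|^2+a}{|\kappa+\psi|^2}\le\operatorname{Re}\frac1{\kappa+\psi}.$$
Hence $\mathbb ER(\zeta)\le2G_n(0)$, and so $R(\zeta)\le4G_n(0)$ with probability at least $1/2$. Every atom of $\zeta$ has mass at most $G_n(0)/n\lesssim n^{-1/2}$, and the claim follows. ∎

## 3 Favorite sites of transient walks

Throughout this section the walk is transient. Write $1-\gamma=e^{-\alpha}$. For $\varepsilon>0$, put
$$R_m=\lfloor e^{\varepsilon m}\rfloor,\qquad n_m=\lfloor e^{(\alpha+\varepsilon)m}\rfloor.$$

### 3.1 Excluding close pairs

Let $\Omega_m$ be the event that $T_m^m\le n_m$ and that, for each $i\le m$, no site $y\ne X_m^i$ with $\xi(y,\infty)\ge m$ is visited during $(T_m^i,T_m^i+R_m]$.

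**Lemma 3.1.** *If $\varepsilon$ is small enough, then $\mathbb P(\Omega_m^c)\le e^{-cm}$ for large $m$.*

*Proof.* Choose $r$ so that the walk returns within $r$ steps with probability at least $e^{-\alpha-\varepsilon/3}$. Cut $[0,n_m]$ into blocks of $rm$ steps. Independently, each block visits its initial site $m$ times with probability at least $e^{-(\alpha+\varepsilon/3)m}$. By Chebyshev's inequality, at least $e^{\varepsilon m/2}$ blocks do so, outside an event of probability $e^{-cm}$.

The probability that some site visited by time $n_m$ receives more than $Cm$ visits is at most $(n_m+1)e^{-\alpha Cm}$. Taking $C$ large, we conclude that $\mathbb P(T_m^m>n_m)\le e^{-cm}$.

Next, fix $w\ne0$ and watch the walk on $\{0,w\}$. This gives a substochastic matrix
$$Q=\begin{pmatrix}a&b\\b'&a\end{pmatrix},$$
whose diagonal entries agree by time reversal. One of the two loops in (A) avoids $w$, so $a\ge q$.

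Put $\vartheta=e^{-\alpha/2}$. The return probability is $\vartheta^2=a+bb'/(1-a)$, which rearranges to $(\vartheta-a)^2-bb'=a(1-\vartheta)^2$. The spectral radius of $Q$ therefore satisfies
$$a+\sqrt{bb'}\le\rho:=\vartheta-q(1-\vartheta)^2/2.$$
Expanding $Q^j$ shows that its row sums are at most $C(j+1)\rho^j$, uniformly in $w$.

Suppose $T_m^m\le n_m$ but $\Omega_m$ fails. Then there are two sites, each visited at least $m$ times, such that the walk passes from one to the other within $R_m$ steps. The first visit to this pair occurs by time $n_m$. Apply the Markov property at that time, and let $w$ be the displacement to the other site.

The chain with matrix $Q$ must then make at least $2m-1$ transitions, one of which changes site within $R_m$ steps. Summing over the index of that transition bounds the probability by $Cm^3\rho^{2m}h_w$. Here $h_w$ is the sum of the probabilities of hitting $w$ and $-w$ within $R_m$ steps, so $\sum_wh_w\le2R_m$. The total probability is at most
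$$Cn_mR_m\,m^3\rho^{2m}\le Cm^3e^{2\varepsilon m}(\rho/\vartheta)^{2m}.$$
It suffices to take $\varepsilon<\log(\vartheta/\rho)$. ∎

### 3.2 Proof of Theorem 1.2

Fix such an $\varepsilon$, and put
$$\delta_m=\sum_{R_m<j\le n_m}\mathbb P(S_j=0),\qquad\bar\delta_m=\sum_{j>R_m}\mathbb P(S_j=0).$$

**Lemma 3.2.** *For large $m$ and $1\le k<m$,*
$$\mathbb P(\mathcal N_m>k)\le(\gamma+\bar\delta_m)^k+e^{-cm},\tag{3.1}$$
$$\mathbb P(\mathcal N_m>k\mid\mathcal F_{T_m^1})\ge\gamma^k\big(1-k\delta_m-\mathbb P(\Omega_m^c\mid\mathcal F_{T_m^1})\big).\tag{3.2}$$

*Proof.* On $\Omega_m$ we have $T_m^{i+1}>T_m^i+R_m$ for all $i\le k$. If also $\mathcal N_m>k$, then the walk avoids $X_m^i$ during $(T_m^i,T_m^i+R_m]$ for each $i\le k$. The strong Markov property gives (3.1).

For (3.2), let $\Omega'$ be the part of $\Omega_m$ on which, for every $i\le k$, the site $X_m^i$ is not visited during $(T_m^i+R_m,n_m]$. Its conditional probability is at least the expression in parentheses in (3.2).

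On $\Omega'$, take the path up to $T_m^{k+1}$. For each $i\le k$, erase the piece between $T_m^i$ and the last visit to $X_m^i$. These pieces are disjoint, and the $i$-th piece contains no $X_m^j$ with $j\ne i$. The resulting path agrees with the original one up to $T_m^1$. It is a possible value of $(S_n)_{n\le T_m^{k+1}}$ on the event $\{\mathcal N_m>k\}$.

Every preimage of this path is recovered by inserting a closed path at each of its times $T_m^1,\dots,T_m^k$. The closed paths at a given site, including the empty one, have total weight $1/\gamma$. Hence
$$\mathbb P(\Omega'\mid\mathcal F_{T_m^1})\le\gamma^{-k}\,\mathbb P(\mathcal N_m>k\mid\mathcal F_{T_m^1}).\qquad∎$$

For fixed $k$, Lemma 3.2 gives $\mathbb P(\mathcal N_m>k)\to\gamma^k$. Also $\gamma\le p_m\le1$. The transient case of Theorem 1.1 therefore follows once Theorem 1.2 is proved.

*Proof of Theorem 1.2.* We have $\mathbb P(T_m^1\le n)\le(n+1)e^{-\alpha(m-1)}$. With Lemma 3.1, this shows that almost surely $e^{\alpha m/2}\le T_m^1\le n_m$ for large $m$. Thus $\log\log n=\log m+O(1)$ when $\xi^*(n)=m$.

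By Lemma 3.1, $\mathbb P(\Omega_m^c\mid\mathcal F_{T_m^1})\to0$ almost surely. Since $\{\mathcal N_m>k\}\in\mathcal F_{T_{m+1}^1}$, the bound (3.2) and Lévy's conditional Borel–Cantelli lemma give
$$\sum_{m:\ k_m<m,\ k_m\delta_m\le1/4}\gamma^{k_m}=\infty\quad\Longrightarrow\quad\mathcal N_m>k_m\text{ infinitely often, a.s.}\tag{3.3}$$

By (3.1) and Borel–Cantelli, $\limsup\mathcal N_m/\log m\le\beta$. For the reverse inequality take $k_m=\lfloor\beta\log m\rfloor$, so that $\gamma^{k_m}\ge1/m$. Exchanging the order of summation gives
$$\sum_m\delta_m/m\lesssim\sum_j\mathbb P(S_j=0)<\infty.$$
Consequently $\sum1/(m\log m)$ converges over those $m$ with $k_m\delta_m>1/4$. It therefore diverges over the remaining $m$, and (3.3) applies.

The additional hypothesis holds for $d\ge3$ because $\mathbb P(S_j=0)\lesssim j^{-d/2}$ [10, P7.6]. It gives $\bar\delta_m\log m\to0$. Replacing $k_m$ by $\min\{k_m,\lceil2\beta\log m\rceil\}$ does not affect the convergence of $\sum\gamma^{k_m}$. By (3.1), it also changes the event $\{\mathcal N_m>k_m\text{ i.o.}\}$ only by a null set. The integral test now follows from (3.1) and (3.3).

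For the last assertion, take $k_m=\lfloor\beta(\log m+b\log\log m)\rfloor$. The series then diverges exactly when $b\le1$. ∎

## 4 Favorite sites of recurrent walks

In this section the chain is irreducible and recurrent, and satisfies (A) and (B).

A *quota* is an integer-valued function $\tau$ on the sites with $\tau\ge u$, for some integer $u\geq1$. A site $x$ is *full* once its local time is at least $\tau(x)$. Non-constant quotas will let us restart the chain at a stopping time. Put $s=\lceil1/p_u\rceil$, so that $s\lesssim\sqrt u$.

Let $A_x^L(t)$ be the event that, at the time of the $t$-th visit to $x$, fewer than $L$ other sites are full. Denote the excursions from $x$ by $e_1,e_2,\dots$. They are i.i.d. and independent of the path up to the first visit to $x$. The event $A_x^L(t)$ depends on that initial path and, symmetrically, on $e_1,\dots,e_{t-1}$.

Let $\pi_y(L)$ be the probability that $y$ is among the first $L$ sites to become full. Then $\pi_y(L)=\mathbb P(A_y^L(\tau(y)))$ and $\sum_y\pi_y(L)=L$.

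### 4.1 The number of near-favorite sites

Define
$$Z_L(r)=\sum_x\mathbb P\big(A_x^L(\tau(x)-r)\big).$$

**Proposition 4.1.** *There is a constant $C_1$ such that, for every quota, every $L\ge1$ and every integer $0\le r\le u/2$,*
$$Z_L(r)\le L\,(2e^{C_1rp_u}-1).$$

We begin with the resampling step. Let $b_{n,\nu}$ be the mass function of the binomial law with parameters $n$ and $\nu$.

**Lemma 4.2.** *Let $B$ be a finite set with $x\in B$ and $y\notin B$. Let $\Phi$ be a set of excursions from $x$, of probability $\nu$, that contains every excursion leaving $B$. Let $T$ be the time at which $y$ becomes full, and let $N$ be the number of excursions in $\Phi$ begun before $T$. Then for $t\ge1$ and any set $I$ of nonnegative integers,*
$$\mathbb P\big(A_y^L(\tau(y)),\ \xi(x,T)=t,\ N-1\in I\big)\le\pi_y(L+\#B)\,\max_{n\in I}\nu\,b_{t-1,\nu}(n).$$

*Proof.* Condition on the path up to the first visit to $x$ and on the subsequence of excursions that belong to $\Phi$. This determines the order of all visits to sites outside $B$. It therefore determines $N$, and also the event $F$ that fewer than $L$ sites outside $B$ become full before $y$.

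The indices $i$ with $e_i\in\Phi$ still form a Bernoulli process with parameter $\nu$. If $N\ge1$, then $\xi(x,T)$ is the $N$-th such index, which equals $t$ with conditional probability $\nu\,b_{t-1,\nu}(N-1)$. To finish, note that
$$A_y^L(\tau(y))\subset F\subset A_y^{L+\#B}(\tau(y)).\qquad∎$$

*Proof of Proposition 4.1.* Since $Z_L(0)=L$, it suffices to prove that for $r+1\le u/2$,
$$Z_L(r+1)-Z_L(r)\le Cp_u\,(Z_L(r)+L),\tag{4.1}$$
with $C$ independent of $L$.

Fix $x$. Put $t=\tau(x)-r-1\ge u/2$, $A=A_x^L(t)$ and $A'=A_x^L(t+1)$. The left side of (4.1) is $\sum_x\mathbb P(A\setminus A')$. On $A\setminus A'$, the $L$-th site to become full, which we call $y$, does so during $e_t$.

Let $\Phi_j$ be the set of excursions that leave $B_j(x)$, and let $\nu_j\le2^{-j}$ be its probability. Define the shortage of such excursions, and a threshold for it, by
$$D_j=(t-1)\nu_j-\#\{i\le t-1:e_i\in\Phi_j\},\qquad\Delta=4C_0\,t\,p_t.$$
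By irreducibility the sets $B_j(x)$ exhaust the state space. So $A\setminus A'$ is the union of three events:

* $E^1_x$, on which $y\in B_1(x)$;
* $E^2_x$, on which $y\in B_{j+1}(x)\setminus B_j(x)$ and $D_j>\Delta$, for some $j\ge1$;
* $E^3_x$, on which $y\in B_{j+1}(x)\setminus B_j(x)$ and $D_j\le\Delta$, for some $j\ge1$.

*The first event.* Given $x$ and $y$, one of the loops $\omega_x,\omega'_x$ avoids $y$. Apply Lemma 4.2 with $B$ the vertex set of that loop and $\Phi$ the set of all other excursions. As $1-\nu\ge q$, we have $\max_n\nu\,b_{t-1,\nu}(n)\lesssim t^{-1/2}$. Each $y$ is paired with at most $V_1$ sites $x$, so
$$\sum_x\mathbb P(E_x^1)\lesssim V_1(L+\ell)\,u^{-1/2}\lesssim Lp_u.\tag{4.2}$$

*The second event.* Scale $j$ contributes only if $t2^{-j}>\Delta$. In that case $2^{-j}>C_0p_t$, so (2.1) gives $2^{-j}\log V_{j+1}\le C_0^2\,tp_t^2$.

The binomial mass function increases below its mean. Combining this with Chernoff's bound, for $n<(t-1)\nu_j-\Delta$ we get
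$$b_{t-1,\nu_j}(n)\le\frac2\Delta\,\mathbb P\Big(\mathrm{Bin}(t-1,\nu_j)\le(t-1)\nu_j-\frac\Delta2\Big)\le\frac2\Delta\exp\Big(-\frac{2^j\Delta^2}{8t}\Big)\le\frac{2}{\Delta V_{j+1}^2}.$$
Moreover $1/\Delta\lesssim p_t\lesssim p_u$. Apply Lemma 4.2 with $B=B_j(x)$ and $\Phi=\Phi_j$. Each $y$ is paired with at most $V_{j+1}$ sites $x$, so
$$\sum_x\mathbb P(E_x^2)\lesssim\sum_{j\ge1}V_{j+1}(L+V_j)\frac{2^{-j}p_u}{V_{j+1}^2}\lesssim Lp_u.\tag{4.3}$$

*The third event.* For $z>0$ let $J(z)=\min\{j\ge1:D_j\le z\}$. It is finite because $D_j\le t2^{-j}$. If $z\ge\Delta$, then $e_t\in\Phi_{J(z)}$ on $E_x^3$. The excursion $e_t$ is independent of $(A,J(z))$, and $\nu_{J(z)}\le1/2$. Therefore
$$\begin{aligned}\mathbb P(E_x^3)&\le\mathbb E[\nu_{J(z)};A]-\mathbb P(A',\,e_t\in\Phi_{J(z)})\\&\le\tfrac12\mathbb P(A\setminus A')+\mathbb E[\nu_{J(z)};A']-\mathbb P(A',\,e_t\in\Phi_{J(z)}).\end{aligned}$$

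Let $D'_j=D_j-1_{\{e_t\in\Phi_j\}}$, which is symmetric in $e_1,\dots,e_t$. Define $J'$ from $D'$ as $J$ was defined from $D$. For $z\ge\Delta+1$ we have $J'(z)\le J(z)\le J'(z-1)$.

Put $J^*=J'(z-1)$. By exchangeability,
$$\mathbb P(A',\,e_t\in\Phi_{J(z)})\ge\mathbb P(A',\,e_t\in\Phi_{J^*})=\mathbb E\Big[\frac{\#\{i\le t:e_i\in\Phi_{J^*}\}}t;A'\Big]\ge\mathbb E\Big[\nu_{J^*}-\frac zt;A'\Big].$$
It follows that
$$\mathbb P(E_x^3)\le\tfrac12\mathbb P(A\setminus A')+\mathbb E\Big[\nu_{J'(z)}-\nu_{J'(z-1)}+\frac zt;A'\Big].$$
Average over $z=\Delta+1,\dots,\Delta+\lceil\Delta\rceil$. The differences telescope, so the last term is at most
$$\Big(\frac1\Delta+\frac{2\Delta+1}t\Big)\mathbb P(A')\lesssim p_u\,\mathbb P(A').$$

We have shown that
$$\mathbb P(A\setminus A')\le2\mathbb P(E_x^1)+2\mathbb P(E_x^2)+Cp_u\mathbb P(A').$$
Summing over $x$ and using (4.2) and (4.3) gives (4.1). ∎

### 4.2 The upper bound

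For $\omega\in\{\omega_x,\omega'_x\}$, let $\Lambda(\omega)$ be the number of copies of $\omega$ among the first $\tau(x)-1$ excursions from $x$. Put
$$W_x=\max\Big\{1,\ \frac{\Lambda(\omega_x)}{q(\omega_x)(\tau(x)-1)},\ \frac{\Lambda(\omega'_x)}{q(\omega'_x)(\tau(x)-1)}\Big\}^{s}.$$

**Lemma 4.3.** *For fixed integers $K,L\ge1$ and large $u$,*
$$\sum_x\mathbb E\big[W_x^K;A_x^L(\tau(x))\big]\le C.$$

*Proof.* Write $t=\tau(x)-1$ and $j=Ks$, and let $(\Lambda)_j=\Lambda(\Lambda-1)\cdots(\Lambda-j+1)$. If $\Lambda\ge qt$, then $\Lambda^j\lesssim(\Lambda)_j$, because $j^2\lesssim t$. Thus
$$W_x^K\le1+C\sum_{\omega\in\{\omega_x,\omega'_x\}}\frac{(\Lambda(\omega))_j}{(q(\omega)t)^j}.$$
By exchangeability,
$$\begin{aligned}\mathbb E\big[(\Lambda(\omega))_j;A_x^L(t+1)\big]&=(t)_j\,\mathbb P\big(A_x^L(t+1),\ e_{t-j+1}=\dots=e_t=\omega\big)\\&\le(q(\omega)t)^j\,\mathbb P\big(A_x^L(t+1-j)\big).\end{aligned}$$
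The sum in the lemma is therefore at most $L+CZ_L(Ks)$, which is bounded by Proposition 4.1. ∎

For distinct sites $F=(x_0,\dots,x_k)$ and integers $\mathbf r=(r_0,\dots,r_k)$, let $\Gamma(F,\mathbf r)$ be the set of finite paths that end at $x_0$, visit each $x_i$ exactly $\tau(x_i)-r_i$ times, and make no site outside $F$ full.

**Proposition 4.4.** *Fix integers $k\ge1$ and $K\ge0$. For large $u$, uniformly in $0\le r_i\le Ks$,*
$$\sum_F\mu(\Gamma(F,\mathbf r))\lesssim p_u^k.$$

*Proof.* Put $M=(k+1)(K+1)$ and $L=(k+1)\ell$. Choose integers $j_0,\dots,j_k\in(Ks,(K+1)s]$. For each $i$, insert $j_i$ copies of $\omega_{x_i}$ into a path of $\Gamma(F,\mathbf r)$. There are at most $Ms$ insertions in all.

In the resulting path $\eta$, every $x_i$ is full. Moreover $\eta$ lies in the set $\Gamma^*$ of paths that have at most $L$ full sites and end at a full site whose quota is exceeded by at most $Ms$.

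Fix $x\in F$. Each insertion destroys at most one copy of $\omega_x$, and $\eta$ has at most $\tau(x)-1+Ms$ completed excursions from $x$. So at every stage the number of copies of $\omega_x$ is at most $\Lambda(\omega_x)+2Ms$, where $\Lambda$ is evaluated on $\eta$. At every stage the number of completed excursions from $x$ is at least $\tau(x)-1-Ks$. Hence
$$\rho_{\omega_x}\le W_x^{1/s}(1+Cs/u)$$
throughout. Since $s^2\lesssim u$, the product in Lemma 2.2 is at most
$$C\prod_{x\in F}W_x^{K+1}\le C\sum_{x\text{ full in }\eta}W_x^M.$$

Given $\eta$, there are at most $L^{k+1}$ possibilities for $F$. Given $\eta$ and $F$, the numbers $j_i$ are determined by the equations
$$\xi(x_i)-\tau(x_i)+r_i=\sum_{i'}j_{i'}1_{\{x_i\in\omega_{x_{i'}}\}},\qquad 0\le i\le k,$$
where $\xi(x_i)$ is the local time in $\eta$. Indeed, by (A) this system is triangular with unit diagonal. Summing Lemma 2.2 over $F$ and over the $s^{k+1}$ choices of $(j_i)$ gives
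$$s^{k+1}\sum_F\mu(\Gamma(F,\mathbf r))\lesssim\sum_{\eta\in\Gamma^*}\mu(\eta)\sum_{x\text{ full in }\eta}W_x^M.$$

A trajectory has at most $L(Ms+1)$ initial segments in $\Gamma^*$. A site that is full in such a segment is among the first $L$ sites to become full. By Lemma 4.3, the right side is $O(s)$. ∎

Let $\mathrm{Tie}_k(\tau)$ be the event that $k+1$ sites become full before any site exceeds its quota. Taking $\mathbf r=0$ gives
$$\mathbb P(\mathrm{Tie}_k(\tau))\lesssim p_u^k\qquad\text{for every quota }\tau\ge u\ge1.\tag{4.4}$$
For bounded $u$ this bound is trivial.

Now let $\tau\equiv m$, and define
$$Y_r=\#\{x:\xi(x,T_m^1)\ge m-r\}.$$
For integers $0\le r<m$ we have $Y_r=\sum_x1_{A_x^1(m-r)}$, so $\mathbb EY_r=Z_1(r)$. Apply Proposition 4.4 with $k=2$ and $r_0=0$, and sum over $1\le r_1,r_2\le Ks$. This bounds $\mathbb E[(Y_{Ks}-1)(Y_{Ks}-2)]$, and so for large $m$,
$$\mathbb EY_{Ks}^2\le C(K).\tag{4.5}$$

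### 4.3 The lower bound

In this subsection the chain is either a recurrent walk on $\mathbb Z^d$, or a walk as in Theorem 1.3 that satisfies (1.3). We write $p=p_m$ and $s=\lceil1/p\rceil$.

**Proposition 4.5.** *For every $L$ there are an integer $K$ and a constant $c>0$ such that, for large $m$,*
$$\mathbb P(T_{m-Ks}^L\le T_m^1)=\mathbb P(Y_{Ks}\ge L)\ge c.$$

*Proof for graphs.* Choose $j$ with $2^{j-1}<\sqrt m\le2^j$. Starting from any $x$, the first $m$ excursions stay in $B_j(x)$ with probability at least $e^{-2\sqrt m}$. An excursion from $x$ visits $y$ on average $\deg y/\deg x$ times. So, given that the $m$ excursions stay in $B_j(x)$, their expected total length is at most $CmV_j\le e^{C\sqrt m}$.

Repeating this trial $\lceil e^{3\sqrt m}\rceil$ times shows that $\mathbb P(T_m^1\le n)\to1$, where $n=e^{C'\sqrt m}$.

By (1.3) and Markov's inequality, with probability at least $1-CL/K$, none of the first $L$ sites to reach level $m-Ks$ receives $Ks$ further visits by time $n$. If this happens and $T_m^1\le n$, then $X_m^1$ is not one of these sites, so $T_{m-Ks}^L<T_m^1$. Take $K$ large. ∎

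*Proof for $\mathbb Z^d$.* Take $\tau\equiv m$. Write $A_x(t)=A_x^1(t)$, $a_x(t)=\mathbb P(A_x(t))$ and $H(t)=\sum_xa_x(t)$. The function $H$ is non-increasing, $H(m)=1$, and $H(m-r)=\mathbb EY_r$.

*Step 1: if $H$ is flat somewhere, many sites are near the maximum.* Let $h$ be an integer, and let $U\subset\mathbb Z^d\setminus\{0\}$ be a finite set with $2R(y)\le h$ for all $y\in U$. For $m-Ks<t\le m$, put
$$\delta=m-t+1+2m\big(H(t-1)-H(t-1+h)\big).$$
We claim that
$$\mathbb P(Y_{4\delta}\ge\#U/2)\ge c(K).\tag{4.6}$$

Fix $x$ and $y\in U$, and let $v(e)$ be the number of visits of an excursion $e$ to $x+y$. Counting measure is invariant, so $\mathbb Ev(e)=1$.

An excursion conditioned to visit $x+y$ has three independent parts: a path to $x+y$, a geometric number of returns to $x+y$ avoiding $x$, and a path back to $x$. Biasing its law by $v$ replaces the geometric number by the sum of two independent copies of it. Hence the local times of a $v$-biased excursion are stochastically dominated by the combined local times of two independent excursions conditioned to visit $x+y$.

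Among $h$ independent excursions, at least two visit $x+y$ with probability at least $1/2$, because the mean number that do is at least $2$. It follows that
$$\mathbb E[v(e_{t-1});A_x(t-1)\setminus A_x(t)]\le2\big(a_x(t-1)-a_x(t-1+h)\big).$$
Also $\mathbb E[v(e_{t-1});A_x(t-1)]=a_x(t-1)\ge a_x(t)$. By exchangeability,
$$\mathbb E\Big[\sum_{i<t}v(e_i);A_x(t)\Big]\ge(t-1)\Big(a_x(t)-2\big(a_x(t-1)-a_x(t-1+h)\big)\Big).$$

Consider the probability measure on pairs $(x,S)$ given by $H(t)^{-1}\mathbb P(\,\cdot\cap A_x(t))$, and recall that $H(t)\ge1$. Under this measure, the quantity $m-\xi(x+y,T_m^1)$ is nonnegative and has mean at most $\delta$. By Markov's inequality, with probability at least $1/2$ it is at most $4\delta$ for at least half of the $y\in U$. This says that
$$\mathbb E\big[Y_{m-t};\,Y_{4\delta}\ge\#U/2\big]\ge H(t)/2\ge1/2.$$
Cauchy–Schwarz and (4.5) now give (4.6).

*Step 2: the case $mp^2>M$, for a large constant $M$.* Let $n$ attain the supremum in (1.2). Then
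$$p\,g(n)\le1,\qquad M<mp^2g(n)\le\log n.$$
Lemma 2.3 provides $U$ with $\#U\ge c\sqrt n$, and $h\le C_2g(n)\le C_2s$.

Let $K\ge C_2$, and suppose that $H(m-Ks)\le2L$. The interval $[m-Ks,m]$ contains at least $Ks/(2h)$ non-overlapping intervals of length $h$. Across one of them, $H$ drops by at most $4Lh/(Ks)$. For the corresponding $t$ we have $\delta\le Ks+8LC_2\,g(n)mp/K$, and hence
$$\delta\le Ks+\frac{8LC_2}K\,m,\qquad\delta p\le2K+\frac{8LC_2}K\log n.$$

Fix $K$ so large that $4\delta\le m/2$ for large $m$ and $32C_1C_2L/K\le1/4$. Then (4.6) and Proposition 4.1 give
$$c(K)\sqrt n\le\mathbb EY_{4\delta}\le2e^{8C_1K}n^{1/4}.$$
Since $\log n>M$, this is impossible if $M$ is large enough in terms of $K$.

Therefore $\mathbb EY_{Ks}>2L$. The Paley–Zygmund inequality and (4.5) give $\mathbb P(Y_{Ks}\ge L)\ge c$.

*Step 3: the case $mp^2\le M$.* Take a fixed set $U$ of $2L$ nonzero sites, a corresponding constant $h$, and $t=m-h+1$. By Proposition 4.1, $H(m-h)-H(m)\lesssim p$. So $\delta\lesssim1+mp\lesssim s$. After enlarging $K$, the proposition follows from (4.6). ∎

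**Proposition 4.6.** *Fix $k\ge1$. For large $m$ and every quota with $m-s\le\tau\le m$,*
$$\mathbb P(\mathrm{Tie}_k(\tau))\gtrsim p_m^k.$$

*Proof.* Let $L=2\ell^2(k+1)$, and take $K$ from Proposition 4.5. Put
$$m'=m-(K+4)s,\qquad m''=m'-Ks.$$
Since $p_{m'}\ge p_m$, Proposition 4.5 at level $m'$ gives $\mathbb P(T_{m''}^L\le T_{m'}^1)\ge c$.

Apply Lemma 4.3 with the constant quota $m''$, together with Markov's inequality. After discarding an event of probability at most $c/2$, we may assume that $W_x\le C$ for each of the first $L$ sites to reach level $m''$. For these sites and both of their loops,
$$\frac{\Lambda(\omega)}{q(\omega)(m''-1)}\le1+\frac Cs.\tag{4.7}$$
Let $\Gamma$ be the set of remaining paths, stopped at $T_{m''}^L$. Then $\mu(\Gamma)\ge c/2$.

Take $\eta\in\Gamma$. It has $L$ sites with local time in $[m'',m']$, and no site with larger local time. By (A), we can choose greedily, by a fixed rule, a set $F$ of $k+1$ of these sites that contains the endpoint of $\eta$ and for which the sets $\omega_x\cup\omega'_x$, $x\in F$, are disjoint.

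At each $x\in F$, insert just enough loops to bring the local time of $x$ to $\tau(x)$, alternating between $\omega_x$ and $\omega'_x$. At most $m-m''=(2K+4)s$ loops are needed at $x$. A site outside $F$ lies on at most one of the loops used, so its final local time is at most
$$m'+(K+2)s=m-2s,$$
which is below its quota. The new path thus realizes $\mathrm{Tie}_k(\tau)$ and ends when the $(k+1)$-th site becomes full.

By (4.7), throughout the insertions we have $\rho_\omega\le1+C/s+Cs/m\le1+C'/s$. There are $O(s)$ insertions, so the product in Lemma 2.2 is bounded.

Partition $\Gamma$ according to $F$, the endpoint, and the local times on $F$, and apply Lemma 2.2 to each class. The new path determines $F$ and the endpoint. The original local time of the endpoint is $m''$. Each new path therefore arises from at most $(Ks+1)^k$ classes, and
$$c/2\le C(Ks+1)^k\,\mathbb P(\mathrm{Tie}_k(\tau)).\qquad∎$$

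### 4.4 Proof of Theorems 1.1 and 1.3

The transient case was settled in Section 3. Otherwise Lemma 2.1 applies. Let $E_m=\{\mathcal N_m>k\}$, which is $\mathrm{Tie}_k(\tau)$ for $\tau\equiv m$.

The bound (4.4) gives $\mathbb P(E_m)\lesssim p_m^k$. If $\sum_mp_m^k<\infty$, then by Borel–Cantelli $\mathcal N_m\le k$ eventually. This proves the upper bounds in both theorems, including the first part of Theorem 1.3.

From now on, assume the setting of Section 4.3. Proposition 4.6 gives $\mathbb P(E_m)\gtrsim p_m^k$. It remains to show that $E_m$ occurs infinitely often when $\sum_mp_m^k=\infty$.

Fix $n\ge1$, and restart the chain at time $n$ with quota $m-\xi(\cdot,n-1)$. Since $s\to\infty$, Proposition 4.6 gives
$$\mathbb P(E_m\mid\mathcal F_n)\ge c\,p_m^k\qquad\text{for }m\ge m_0(n),$$
where $c$ does not depend on $n$. We may take $m_0(n)>n+1$.

On $E_m$, restart the chain at time $T=T_m^{k+1}$ with quota $m+u-\xi(\cdot,T-1)\ge u$. By (4.4),
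$$\mathbb P(E_m\cap E_{m+u}\mid\mathcal F_n)\le Cp_u^k\,\mathbb P(E_m\mid\mathcal F_n).$$

For $m_0(n)\le m_1\le m_2$, let $N=\sum_{m=m_1}^{m_2}1_{E_m}$. The last two bounds give
$$\mathbb P(N>0\mid\mathcal F_n)\ge\frac{\mathbb E[N\mid\mathcal F_n]^2}{\mathbb E[N^2\mid\mathcal F_n]}\ge\frac{c\sum_{m=m_1}^{m_2}p_m^k}{1+2C\sum_{u=1}^{m_2}p_u^k}.$$
Let $m_2\to\infty$ and then $m_1\to\infty$. We obtain
$$\mathbb P(E_m\text{ i.o.}\mid\mathcal F_n)\ge\frac c{2C}\qquad\text{for every }n.$$
By Lévy's zero–one law, $E_m$ occurs infinitely often almost surely. ∎
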